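\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{Lie group actions on factors and\\ noncommutative homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\Dl}{\Delta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hl}{\mathfrak{h}}
\newcommand{\kl}{\mathfrak{k}}
\newcommand{\pl}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ox}{\otimes}
\newcommand{\vox}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

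\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}{Example}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
For any action of a Lie group on a factor, we prove that the relative
commutant of the factor in the crossed product is carried by a normal
subgroup whose identity component is nilpotent modulo inner
automorphisms. Hence an outer action is strictly outer as soon as its
restriction to the nilradical is, and every noncommutative homogeneous
space of a Lie group is induced from a factor on which a nilpotent group
already acts transitively. No trace, compactness or summability is assumed.
\end{abstract}

\section{Introduction}

Many of the noncommutative spaces on which one can do differential
geometry are made from a few commuting flows. This is true of the
noncommutative tori, of the spheres of Connes and Landi \cite{CL}, and of
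all Rieffel deformations \cite{RDef}. V\'arilly \cite{Var} placed those
spheres in a large family of quantum homogeneous spaces, each a Moyal
deformation along a torus, and he closed by asking whether this reliance on
commuting directions is unavoidable.

Hawkins \cite{Haw} showed that it is, at the semiclassical level. Far from
the classical limit, the question concerns group actions on factors.
Ergodic actions of compact abelian groups yield twisted group algebras
\cite{OPT}, those of any compact group yield finite injective algebras
\cite{HKLS}, and those of $SU(2)$ yield only type~I algebras \cite{Was}. We
know of no published extension of this last result to all simple compact
groups. For noncompact groups there are many examples
\cite{RHeis,RInt,DC}, and one would like a structure theorem.

Behind this lies a problem about arbitrary actions: to locate the relative
commutant $M' \cap (M \rtimes G)$ of a factor $M$. The action is called
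\emph{strictly outer} when that algebra is trivial \cite{Vaes}, which for
nondiscrete groups is stronger than being outer. The two notions agree on
full factors, by Marrakchi and Vaes \cite{MV}; Morando \cite{Mor} confines
the relative commutant to the elements acting without spectral gap; and
Houdayer and Marrakchi \cite{HM} analyze it for abelian groups. The
homogeneous spaces lie at the opposite extreme, where the relative
commutant is spread over the whole group and $M$ is injective.

We obtain a constraint valid for every Lie group and every factor. If $N$
is the smallest closed subgroup with
$M' \cap (M \rtimes G) \subseteq M \rtimes N$, then \emph{the last term of
the lower central series of the Lie algebra of $N$ acts by inner
automorphisms}. For homogeneous spaces this says that only nilpotent
directions can be deformed; and nonabelian nilpotent ones do occur. The
classical models are the theorems of Zassenhaus and Auslander on discrete
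subgroups \cite[Ch.~VIII]{Rag} and of Carri\`ere on Riemannian foliations
\cite{Car}. We also borrow Connes' principle that an essential spectrum is
a group \cite{Con}. The use of the continuous core and of a joint
spectrum on the relative commutant has an abelian precedent in~\cite{HM}.

In Section~\ref{sec:dist} we treat the relative commutant as an algebra of
distributions on the group, and in Section~\ref{sec:norm} we normalize such
distributions without much enlarging their supports.
Section~\ref{sec:limit} attaches a closed subgroup of a phase space to each
high-frequency limit. In Section~\ref{sec:nil} we compare these subgroups
at different scales and arrive at the main theorem. The last section
applies it to homogeneous spaces.

\section{Relative commutants as distributions}
\label{sec:dist}

Lie groups are second countable, and von Neumann algebras have separable
preduals. The intersection $\g^\infty$ of the lower central series of a Lie
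algebra $\g$ is its smallest ideal with nilpotent quotient, and
$[\g,\g^\infty] = \g^\infty$.

Let $\a$ be a continuous action of a Lie group $G$ on a factor $M$. Write
$\lambda,\rho$ for the left and right regular representations, and $\pi(a)$
for the function $g \mapsto \a_{g^{-1}}(a)$. Thus $M \rtimes G$ is generated
by $\pi(M)$ and $1 \ox \lambda(G)$. We use two facts from duality theory
\cite[Chs.~II and~VII]{NT}:
\begin{itemize}
\item[(i)] if a von Neumann algebra carries an action of $G$ and contains
$L^\infty(G)$ equivariantly, it is the weakly closed span of the products
of fixed elements with elements of $L^\infty(G)$;
\item[(ii)] for a closed subgroup $H$, the commutant of
$L^\infty(H\backslash G)$ in $M \rtimes G$ is $M \rtimes H$.
\end{itemize}
The algebra
\[
E := \pi(M)' \cap \bigl(M \vox B(L^2G)\bigr)
\]
is the commutant of the $M$-bimodule $L^2(G,L^2M)$, where $M$ acts by $\pi$
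on the left and in the standard way on the right. Since $M$ is a factor,
$L^\infty(G)$ is maximal abelian in~$E$. Both $\Ad\lambda_g$ and
$\a_g \ox \Ad\rho_g$ preserve $E$, so its centre is $L^\infty(G/N)$ for a
closed normal subgroup $N$, which we call the \emph{support} of the action.

The modular conjugation of the crossed product carries
$M' \cap (M \rtimes G)$ onto the fixed algebra $E^\lambda$, and acts on
$L^\infty(G)$ by inversion. By (i), the centre of $E$ is
$L^\infty(G) \cap (E^\lambda)'$. By (ii), then, $N$ is the smallest closed
subgroup such that $M' \cap (M \rtimes G) \subseteq M \rtimes N$. In
particular, the restriction of $\a$ to $N$ has support~$N$, that is, its
algebra $E$ is a factor. Cutting down by the indicator function of the
identity component, we find the same for $N^0$. So, until the theorem is
stated in Section~\ref{sec:nil}, we assume that
\begin{equation}
\text{$G$ is connected and $E$ is a factor.}
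\label{eq:standing}
\end{equation}

\vspace{6pt}

We shall need a trace. Let $\M$ be the continuous core of $M$, generated by
$M$ and the unitaries $\varphi^{it}$ of a faithful normal state. It has a
trace scaled by the dual action $\theta$, and $\M^\theta = M$. The action
$\a$ extends canonically to $\M$, commuting with $\theta$ and preserving
the trace \cite{HS}. This gives an action $\gamma$ of $\Ga := G \times \R$.
From now on $\pi$, $\lambda$, $\rho$ refer to $\gamma$ and $\Ga$, and we put
\[
P := \M \vox B(L^2\Ga), \qquad \b_h := \gamma_h \ox \Ad\rho_h, \qquad
B := \pi(\M)' \cap \bigl(M \vox \rho(\Ga)''\bigr).
\]
The subalgebra $B$ of $P$ is $\b$-invariant, and the subgroup $\R$ acts
trivially on it. The coproduct $\rho_h \mapsto \rho_h \ox \rho_h$ restricts
to a coaction $\Dl\colon B \to B \vox \rho(\Ga)''$. For $\psi$ in the Fourier
algebra $A(\Ga)$, let $x(\psi) := (\mathrm{id} \ox \psi)\Dl(x)$. This makes
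each $x \in B$ a $B$-valued distribution on $\Ga$, also written $x(dh)$. The
usual rules \cite{Eym}, \cite[Ch.~IV]{NT} apply to compact supports:
$x(1) = x$, supports multiply under products, are inverted by adjoints, and
are conjugated by $\b_h$. An element supported at a single point $h$ has
the form $v \ox \rho_h$ with $v \in M$, and it commutes with $\pi(M)$.
Therefore,
\begin{equation}
\text{if $x \neq 0$ is supported at one point of $\{g\} \times \R$, then
$\a_g$ is inner.}
\label{eq:atom}
\end{equation}

Let $\Sigma \subseteq \Ga$ be the closure of the union of all supports. We
claim that \emph{$\Sigma$ projects onto a dense subset of $G$}. The
unitaries $v_t(g) := \gamma_{g^{-1}}(\varphi^{it})$ of
$\M \vox L^\infty(G)$ normalize $E$ and commute with $L^\infty(G)$. After a
Fourier transformation of $L^2(\R)$, the operator $\pi(\varphi^{it})$ is
$v_t$ tensored with translation by~$t$. So
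$x \mapsto (t \mapsto v_t x v_t^*)$ is an injective $L^\infty(G)$-bimodule
map from $E$ into $\pi(\M)' \cap (M \vox B(L^2\Ga))$, which by (i) is the
closed span of $B\,L^\infty(\Ga)$. For nonzero $F_1,F_2 \in C_c(G)$, we have
$F_1EF_2 \neq 0$ by \eqref{eq:standing}, hence $F_1BF_2 \neq 0$. The
projection of $\Sigma$ therefore meets $(\supp F_1)^{-1}\supp F_2$, which
proves the claim.

A \emph{column} is a family $x = (x_i)$ in $B$ such that
$x^*x := \sum_i x_i^*x_i$ is bounded; we regard it as an operator, of norm
$\|x^*x\|^{1/2}$. Measurable families are allowed, since they can be
expanded in an orthonormal basis. The product of two columns is
$xy := (x_iy_j)$, and we identify the index pairs $(i,j)$ and $(j,i)$ when
comparing $xy$ with $yx$. The maps $\b_h$ and $x \mapsto x(\psi)$ act
entrywise; the latter has norm at most $\|\psi\|_{A(\Ga)}$. We write
$\partial_Z$ for the weak* generator of $\b_{\exp tZ}$, and call $x$
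\emph{smooth} if $h \mapsto \b_h(x)$ is smooth in norm. Then $\|x\|_{C^s}$ is
the largest norm of a derivative of order at most~$s$. For a probability
density $f \in C_c^\infty(G)$, we put $\b_f := \int f(g)\,\b_g\,dg$, with
left Haar measure.

Fix a Euclidean norm on $\g \oplus \R$, and let $U_\dl$ be the exponential
of the closed ball of radius $\dl$; all such radii will be small. Given
$h_0 \in \Ga$, let $\|c\|_{s,\dl}$ be the $C^s$-norm of
$Z \mapsto c(h_0\exp\dl Z)$ on the ball $|Z| \leq 4$. We use integers
$s_0 \ll s_1 \ll s$ depending only on $\dim G$, and the letter $C$ for
constants depending only on $G$ and on choices fixed once for all. For
$\psi$ supported in $h_0U_{4\dl}$,
\begin{equation}
\|\psi\|_{A(\Ga)} \leq C\,\|\psi\|_{s_0,\dl}.
\label{eq:sobolev}
\end{equation}
Indeed, we may take $h_0 = e$. Left translations act unitarily on the
Sobolev space defined by left invariant vector fields of length~$\dl$, and
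$\psi$ is the matrix coefficient between itself and evaluation at~$e$. The
norms of these two vectors contribute the factors $\dl^{\pm(\dim\Ga)/2}$,
which cancel.

Let $e_\nu$, for $\nu \in \Z^{\dim\Ga}$, be the characters of a cube
containing the ball $|Z| \leq 4$. If $x$ is supported in $h_0U_{3\dl}$ and
$c$ is a smooth operator-valued function, we cut off $c$ and expand it in
the $e_\nu$. This defines $\int c(h)\,x(dh)$ and $\int x(dh)\,c(h)$, with
norms at most $C\|c\|_{s_1,\dl}\,\|x\|$.

The basic identities, for $x$ of compact support and $a \in P$ smooth, are
\begin{equation}
a\,x = \int x(dh)\,\b_{h^{-1}}(a), \qquad
x\,a = \int \b_h(a)\,x(dh).
\label{eq:braid}
\end{equation}
To check them, note that $\Dl(x)$ commutes with the function
$h \mapsto \b_{h^{-1}}(a)$, an element of $P \vox L^\infty(\Ga)$. This is
clear when $a$ lies in $\pi(\M)$ or $\lambda(\Ga)$, since then $a$ is
$\b$-fixed and commutes with $B$. For $a \in L^\infty(\Ga)$, the function
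$(h',h) \mapsto a(h'h^{-1})$ commutes with $\rho \ox \rho$. These elements
generate~$P$. Now apply the commutation relation to a test function equal
to $1$ near $\supp x$, and evaluate at $h = e$. This yields the first
identity, and adjoints give the second. Consequently, if
$\supp x \subseteq h_0U_\dl$ and $a$ is a smooth column,
\begin{equation}
\|x\,a - \b_{h_0}(a)\,x\| \leq C\dl\,\|a\|_{C^s}\,\|x\|.
\label{eq:commute}
\end{equation}
In commutator estimates we may replace a selfadjoint $b$ by $F(b)$, at the
cost of the factor $\|\widehat{F'}\|_1$.

The trace enters only once, in the following estimate for columns supported
in $U_\dl$:
\begin{equation}
\Bigl\|\b_f\Bigl(\sum_i x_ix_i^*\Bigr) - \b_f(x^*x)\Bigr\|
\leq C_f\,\dl\,\|x\|^2.
\label{eq:trace}
\end{equation}
It suffices to treat finite families, and to test against states
$\tau(a_0\,\cdot)$ with $a_0 \in P \cap L^1(P,\tau)$. Since $\R$ acts
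trivially on $B$, we may also average over $\R$ with a fixed test function.
The averaged state is $\tau(a\,\cdot)$ with $a$ smooth, and the $L^1$-norms
of the derivatives of $a$ are bounded in terms of $f$ alone. By
\eqref{eq:braid},
\[
\sum_i \tau(a\,x_ix_i^*) - \tau(x^*x\,a)
= \tau\Bigl(x^*\int x(dh)\,\bigl(\b_{h^{-1}}(a) - a\bigr)\Bigr).
\]
Expanding $\b_{h^{-1}}(a) - a$ in the $e_\nu$, with coefficients in $L^1$,
gives \eqref{eq:trace}.

\section{Normalized columns}
\label{sec:norm}

Dividing a column by its modulus usually destroys its support. We avoid
this by first enlarging the column so that multiplication by test functions
acts on it boundedly.

Let $y \neq 0$ be a column with $\|y\| \leq 1$ and
$\supp y \subseteq h_0U_\dl$. Take a density $f$ so concentrated near $e$
that each $g \in \supp f$ conjugates $h_0U_{2\dl}$ into $h_0U_{3\dl}$ and has
$\|\Ad_g^{\pm1}\| \leq 3/2$. Define
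\begin{equation}
X := \Bigl(f(g)^{1/2}\,(1+|\nu|)^{-s_1}\,\b_g\bigl(y(e_\nu)\bigr)\Bigr)_{g,\nu},
\qquad H := X^*X.
\label{eq:X}
\end{equation}
By \eqref{eq:sobolev}, $\|X\| \leq C$. Also $H = \b_f(H_0)$, where
$H_0 \geq y^*y$ does not depend on $f$; so $\|H\|_{C^s} \leq C_f$.
Multiplication by $e_\mu$ acts on the column
$((1+|\nu|)^{-s_1}y(e_\nu))_\nu$ as a weighted shift, of norm at most
$(1+|\mu|)^{s_1}$. Expanding $h \mapsto c(ghg^{-1})$ for each $g$, we obtain
\begin{equation}
\int c(h)\,X(dh) = A_c\,X, \qquad \|A_c\| \leq C\,\|c\|_{s,\dl},
\label{eq:stable}
\end{equation}
where $A_c$ is built from the Fourier coefficients of $c$ and scalar shifts.

By \eqref{eq:braid} and \eqref{eq:stable}, the kernel of $X$ is invariant
under all smooth elements of~$P$. The support projection of $H$ is
therefore central in $P$. It also lies in $M \vox B(L^2\Ga)$, so it
equals~$1$. For $t > 0$, the column
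\begin{equation}
w := \bigl(X(H+r)^{-1}\bigr)_{r\geq t} \qquad\text{has}\qquad
w^*w = H(H+t)^{-1},
\label{eq:w}
\end{equation}
the index $r$ carrying Lebesgue measure. Thus $w^*w$ increases to $1$ as
$t \downarrow 0$.

To restore a small support, take $L \geq 1$ with $L\dl$ small. Let
$\chi \in L^2(\Ga)$ be a fixed smooth bump rescaled to $U_{L\dl}$ and
normalized. Define isometries $V\zeta := \zeta \ox \chi$ and
$V'\zeta := \zeta \ox \rho_{h_0}\chi$, and put $u := V'^*\Dl(w)V$. This is
$w(\psi)$ for $\psi(h) := \langle\rho_h\chi,\rho_{h_0}\chi\rangle$. We claim
that
\begin{equation}
\|u\| \leq 1, \qquad \supp u \subseteq h_0U_{3L\dl}, \qquad
\|u - w\| \leq C/L.
\label{eq:u}
\end{equation}
Only the last part needs proof. The function
$h \mapsto \rho_h\chi - \rho_{h_0}\chi$ has norm
$\|\cdot\|_{s,\dl} \leq C/L$. Write $\tilde X := \Dl(X)$ and
$\tilde H := \Dl(H)$. Then \eqref{eq:stable}, and the same shifts applied
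to $\tilde X$, give
\[
\tilde XV - V'X = aX, \qquad V'^*\tilde X - XV^* = a'\tilde X, \qquad
\|a\|,\ \|a'\| \leq C/L.
\]
Hence $\tilde HV - VH = \tilde X^*(a + a'^*)X$, and the resolvent identity
yields
\[
\tilde X(\tilde H+r)^{-1}V
= \bigl[V' + a - \tilde X(\tilde H+r)^{-1}\tilde X^*(a + a'^*)\bigr]\,
X(H+r)^{-1}.
\]
Since $\|\tilde X(\tilde H+r)^{-1}\tilde X^*\| \leq 1$, we get
$\|\Dl(w)V - V'w\| \leq C/L$, as required.

This normalization respects localization in frequency. Suppose that
$h_0 \in U_{C_1\dl}$, and let $\Phi = \int \b_g\,d\mu(g)$ for a complex measure
$\mu$ on $G$ supported within distance $\varsigma$ of~$e$. Then
\begin{equation}
\|\Phi u - u\| \leq C'(1 + t^{-2})\,
\Bigl(\varsigma + \sup_{g\in\supp f}\|\Phi\b_gy - \b_gy\|\Bigr),
\label{eq:freq}
\end{equation}
for small $\varsigma$, where $C'$ depends only on $f$, $L$, $C_1$ and
$\|\mu\|$. Indeed, conjugation by an element of size $\varsigma$ changes our
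test functions by $O(\varsigma)$ in the rescaled norms. So $\Phi$ commutes
with $x \mapsto x(\psi)$ up to $O(\varsigma)$, and likewise with
$x \mapsto x(e_\nu)$, the polynomial growth in $\nu$ being absorbed by the
weights in \eqref{eq:X}. It commutes with right multiplication by
$(H+r)^{-1}$ up to $O(\varsigma r^{-2})$, because $H$ is Lipschitz. Following
the passage from $y$ to $X$, $w$ and $u$ gives \eqref{eq:freq}.

\vspace{6pt}

Any neighbourhood of a point of $\Sigma$ supports a nonzero element of~$B$.
We normalize it, with $L$ large and $\dl$, $t$ small, and then smooth the
result by an approximate identity on $G$. This proves:
\begin{itemize}
\item[\textbf{(A)}] \emph{Given a neighbourhood of a point of $\Sigma$, a
normal state $\phi$ and $\eta > 0$, there is a smooth column $x$ supported
in that neighbourhood with $\|x\| \leq 1$ and $\phi(x^*x) > 1 - \eta$.}
\end{itemize}
If $x' \neq 0$, we can apply (A) to the functional
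$\phi(x'^*\cdot x')$ with $\phi$ faithful, to get $xx' \neq 0$. Thus
$\Sigma$ is a closed normal subgroup of $\Ga$. Its projection to $G$ is
dense, so it contains all commutators: $[G,G] \times \{0\} \subseteq \Sigma$.

The next statement is a quantitative form of ergodicity. It says that
slowly varying columns of small support are almost invariant under $G$, at
least on a suitable spectral subspace. Fix a faithful normal state $\phi$
of $B$ and an exhaustion $(Q_m)$ of $G$ by compact neighbourhoods of~$e$.
\begin{itemize}
\item[\textbf{(B)}] \emph{For each $m$ there are a smooth $b_m \geq 0$ in $B$
and $0 < \eps_m < m^{-4}$, with $\phi(b_m) < 1/m$ and
$\|b_m\|_{C^s} \leq \eps_m^{-1/4}$, having the following property. If a column
$z$ satisfies $\|z\| \leq m$, $\|\partial_Zz\| \leq m^2|Z|$ and
$\supp z \subseteq U_{m\eps_m}$, then $\|(\b_gz - z)\zeta\| \leq 1/m$ for all
$g \in Q_m$ and all unit vectors $\zeta$ in the spectral subspace
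$\{b_m \leq 1/2\}$.}
\end{itemize}
To prove this, we may smooth $z$, with error $1/10m$, so that
$\|z\|_{C^s} \leq C_m$. By the Lipschitz bound, it is enough to treat a fine
finite net $(g_j)$ for $Q_m$, which we take in the projection of $\Sigma$.
Choose $\dl$ very small compared with $1/mC_m$. By (A), there are smooth
columns $x_j$, of norm at most~$1$ and supported within $\dl$ of a point over
$g_j$, such that $b_m := \sum_j(1 - x_j^*x_j)$ has $\phi(b_m) < 1/m$.

Let $z_j := \b_{g_j}z - z$, and let $o(1)$ refer to $\eps_m \to 0$ with the
other data fixed. We use \eqref{eq:commute} twice. First,
$\|x_jz - \b_{g_j}(z)x_j\| \leq CC_m\dl$. Secondly, $z$ and $\b_{g_j}z$ have
small support, so they commute with $x_j$ and $b_m$ up to $o(1)$. Hence
$\|x_jz_j\| \leq CC_m\dl + o(1)$. Take a smooth cutoff $F$ equal to $1$ on
$[0,1/2]$ and to $0$ beyond $3/4$. Since $x_j^*x_j \geq 1 - b_m$, we have
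$F(b_m)^2 \leq 4F(b_m)\,x_j^*x_j\,F(b_m)$, and so
\[
\|z_jF(b_m)\| \leq 2\,\|x_jF(b_m)z_j\| + o(1) \leq 2\,\|x_jz_j\| + o(1).
\]
A sufficiently small $\eps_m$ now gives (B).

\section{Limit groups at high frequency}
\label{sec:limit}

A column has a position, namely its support, and a frequency under $\b$.
Both add under multiplication. We now show that, after rescaling, the pairs
which occur form a group.

Put $\kl := \g^\infty$, and suppose that $\kl \neq 0$. By Engel's theorem, a
generic $Z_0 \in \g$ acts nonnilpotently on every nontrivial composition
factor of $\kl^*$. Fix such a $Z_0$. Since $[\g,\kl] = \kl$, the module
$\kl^*$ has no invariant vector, so
\begin{equation}
\text{$Z_0$ is not nilpotent on any nonzero submodule of $\kl^*$.}
\label{eq:generic}
\end{equation}
Let $\g = \g^0 \oplus \g^1$ be the Fitting decomposition for $\ad Z_0$, which
is nilpotent on $\g^0$ and invertible on $\g^1$. Then $\g^1 \subseteq \kl$,
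and we choose a complement $\pl \subseteq \g^0$ of $\kl$ in $\g$.

A \emph{scale} is a triple $(\eps,R,S)$ with $1 \leq R \leq S$. It determines
the linear map $D$ of $\g$ which equals $R^{-1}$ on $\kl$ and $S^{-1}$ on
$\pl$. As $\kl$ is an ideal, the representations $g \mapsto D^{-1}\Ad_gD$ are
locally bounded and equicontinuous, uniformly in the scale. The rescaled
bracket $D^{-1}[DZ,DZ']$ is $O(|Z|\,|Z'|/R)$.

For a Schwartz function $\psi$ on $\g$, define the \emph{filter}
\[
\Phi_\psi := \int \psi(Z)\,\chi_0(R^{-1/2}Z)\,\b_{\exp DZ}\,dZ, \qquad
\hat\psi(\xi) := \int \psi(Z)\,e^{i\xi(Z)}\,dZ,
\]
where $\chi_0$ is a smooth cutoff to the unit ball, equal to $1$ near~$0$.
The Campbell--Hausdorff formula and a change of variables show that, in
operator norm on columns,
\begin{equation}
\Phi_\psi\Phi_{\psi'} = \Phi_{\psi*\psi'} + O(R^{-1/2}), \qquad
\partial_{DZ}\Phi_\psi = -\Phi_{\partial_Z\psi} + O(R^{-1/2}|Z|).
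\label{eq:filters}
\end{equation}
With the same error, $\b_g\Phi_\psi\b_g^{-1}$ is the filter of the image of
$\psi\,dZ$ under $D^{-1}\Ad_gD$. All this holds equally for filters defined
by integrating over $\kl$ only.

Fix a free ultrafilter $\omega$ on the integers $m$. Limits are taken along
$\omega$, assertions are made for $m$ in a set belonging to $\omega$, and we
usually suppress the index~$m$. Suppose given, for each $m$, a scale with
$\eps \leq \eps_m$ and $R \geq m$, and a unit vector $\zeta$ in
$\{b_m \leq 1/2\}$. A bounded sequence of columns is \emph{admissible} if its
supports lie in $U_{C_1\eps}$ for some constant $C_1$.

In the norm ultrapower of $B$, let $\Zc$ be the closure of the admissible
sequences whose derivatives of every order are bounded. By
\eqref{eq:commute}, $\Zc$ is a commutative $C^*$-algebra which commutes with
all admissible sequences. The vectors $\zeta$ define a probability measure
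on its spectrum; a character $p$ in the support of this measure will be
called a \emph{point}. By (B), \emph{every point is fixed by $G$}.

If $a$ is an admissible sequence in $B$, then $\b_f(a) \in \Zc$. For a point
$p$, the functional $f \mapsto p(\b_f(a))$ is left invariant, so it equals
$\tau_p(a)\int f$ for a number $\tau_p(a)$. Then $\tau_p$ is a state extending
$p$. It is invariant under $\b_{g_m}$ whenever $g_m$ converges in $G$. Put
$\|x\|_p := \tau_p(x^*x)^{1/2}$.

Let $\dd := (\g \oplus \R) \oplus \g^*$. We say that a column $u$ has
\emph{type} $(v,\ka)$, where $v = (Y,\xi) \in \dd$, if
\[
\|u\| \leq 1, \qquad \supp u \subseteq \{\exp\eps Y' : |Y' - Y| \leq \ka\},
\qquad \|\partial_{DZ}u - i\xi(Z)u\| \leq \ka|Z|.
\]
Let $\La_p$ be the set of those $v$ such that, for every $\ka > 0$, some
sequence $u$ of type $(v,\ka)$ has $\|u\|_p \geq 1 - \ka$. It is closed. The
group $G$ acts on $\dd$, by $\Ad$ on the first summand and by the dual of
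$\sigma_g := \lim D^{-1}\Ad_gD$ on the second. Applying $\b_g$ to $u$ shows
that $\La_p$ is invariant.

To see that \emph{$\La_p$ is a group}, let $u$ have type $(v,\ka)$. If $f$ is
concentrated near $e$, the column $u^f := (f(g)^{1/2}\b_gu)_g$ has type
$(v,2\ka)$, and its squared modulus $\b_f(u^*u)$ lies in $\Zc$. For $u'$ of
type $(v',\ka)$, the product $u^fu'$ therefore has type $(v+v',4\ka)$ and
$\|u^fu'\|_p = \|u\|_p\,\|u'\|_p$. Next, consider the adjoints of the entries
of $u^f$. By \eqref{eq:trace}, they form a column of norm at most $1 + o(1)$,
with seminorm $\|u\|_p$. Applying \eqref{eq:trace} also to the columns
$\partial_{DZ}u - i\xi(Z)u$ shows that this column has type $(-v,C\ka)$, after
multiplication by a scalar tending to~$1$.

Elements of $\La_p$ can be extracted from quite rough data. Consider
admissible sequences $y$ for which the $\partial_{DZ}y$ are bounded. On their
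completion for $\|\cdot\|_p$, the maps $\b_{\exp DZ}$ define a continuous
unitary representation of the \emph{vector} group $\g$. Each such $y$ thus
has a spectral measure on $\g^*$, and $\Phi_\psi$ acts as multiplication by
$\hat\psi$.
\begin{itemize}
\item[\textbf{(C)}] \emph{Suppose that $\supp y \subseteq \exp(\eps Q)$ with $Q$
compact, and that $\xi$ lies in the support of the spectral measure of $y$.
Then $(Y,\xi) \in \La_p$ for some $Y \in Q$.}
\end{itemize}
Indeed, fix a small $\ka$, and choose $\hat\psi$ supported in the $\ka$-ball
about $\xi$ with $\hat\psi(\xi) \neq 0$. Then $\|\Phi_\psi y\|_p > 0$. Split
$y$, by a finite partition of unity, into pieces supported in balls of
radius $\ka^2\eps$ about points $\exp\eps Y$ with $Y \in Q$. Applying
$\Phi_\psi$ to one of these pieces and rescaling, we get $y'$ with
$\|y'\| \leq 1$ and $\|y'\|_p > 0$. It is supported in $h_0U_\dl$, where
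$h_0 := \exp\eps Y$ and $\dl := 2\ka^2\eps$.

Normalize $y'$ as in Section~\ref{sec:norm}, with $L := 1/\ka$. Take $f$
independent of $m$, and so concentrated that its support moves the
$\ka$-ball about $\xi$ into the $2\ka$-ball. Here $H \in \Zc$ and
$p(H) \geq \|y'\|_p^2 > 0$. For $t := \ka\,p(H)$, \eqref{eq:w} and \eqref{eq:u}
give $\|u\|_p \geq 1 - C\ka$. Now let
$\psi'(Z) := e^{-i\xi(Z)}\ka^{\dim\g}\psi_1(\ka Z)$, where $\psi_1$ is fixed
and $\hat\psi_1 = 1$ on the ball of radius~$2$. By \eqref{eq:filters} and
\eqref{eq:freq}, $\Phi_{\psi'}u = u + o(1)$. By the second part of
\eqref{eq:filters}, $\Phi_{\psi'}u$ has type $((Y,\xi),C\ka)$, up to a scalar
tending to~$1$. Letting $\ka \to 0$ along a sequence for which $Y$ converges,
we obtain (C).

\vspace{6pt}

The element $Z_0$ acts on $\dd$, and its Fitting projection $\Pi$ does not
depend on the scale: its range is $\dd^1 := \g^1 \oplus (\g^0)^\perp$. Put
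\[
\rk\La_p := \dim\operatorname{span}\Pi\La_p.
\]
For $v \in \La_p$, the curve $\exp(tZ_0)v - v$ lies in the identity component
of $\La_p$, which is an invariant linear subspace. That subspace thus
contains $Z_0v$. Since $\Pi$ is a polynomial in $Z_0$ without constant term,
\begin{equation}
\operatorname{span}\Pi\La_p \subseteq \La_p.
\label{eq:span}
\end{equation}
This inclusion is the source of rigidity: from rough approximations to a
few vectors of $\dd^1$, it recovers a whole subspace. Note also that
multiplying $\eps$, $R$, $S$ by factors between $1/2$ and $2$ leaves $\Zc$ and
its points unchanged. It transforms $\La_p$ by an invertible linear map
commuting with $\Pi$, and so preserves $\rk\La_p$.

\section{Nilpotency of the support}
\label{sec:nil}

Let $K$ be the connected Lie subgroup with Lie algebra $\kl$, and let $I$ be
the normal Borel subgroup of those $g$ for which $\a_g$ is inner. We suppose
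that $K \not\subseteq I$, and seek a contradiction. With
$d := \dim\g^1 + 1$, we shall find that $\rk\La_p < d$ at low frequencies,
that $\rk\La_p \geq d$ somewhere at very high frequencies, and that the rank
cannot drop on the way down. Fix a density $f$ on $G$ with
$\|\Ad_g^{\pm1}\| < 3/2$ on its support.

\paragraph{Low frequencies.}
\emph{If $R = S = m$, then $\rk\La_p < d$ at every point.} Otherwise, by
\eqref{eq:span}, $\La_p$ contains some $(Y,\xi)$ with $\xi(Z) = \pi$ for some
$Z \in \g$. Take $u$ of type $((Y,\xi),\ka)$ with $\|u\|_p \geq 1 - \ka$, and put
$x := \b_{\exp(Z/m)}u - u$. Then $\|x + 2u\| \leq \ka|Z|$, so $\|x\|_p > 0$ for
small $\ka$. On the other hand, (B) applies to $u$ and gives
$\|\b_g(x)\zeta\| \leq 2/m$ for $g \in \supp f$. Thus $\b_f(x^*x)$ vanishes at
every point, and $\|x\|_p = 0$.

\paragraph{High frequencies.}
\emph{There are scales with $\eps = \eps_m$, and unit vectors in
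$\{b_m \leq 1/4\}$, for which some point has $\rk\La_p \geq d$.}

For $h \in G$, the set $K_h := \{k \in K : h^{-1}khk^{-1} \in I\}$ is a Borel
subgroup of $K$, so it is either null or all of $K$. The projection of
$\Sigma$ is dense and $[\g,\kl] = \kl$. Hence that projection contains
$h_1,\dots,h_l$ with $\sum_j(\Ad_{h_j}^{-1} - 1)\kl = \kl$. The products of
the commutators $h_j^{-1}k_jh_jk_j^{-1}$ then cover a neighbourhood of $e$ in
$K$. Since $K \not\subseteq I$, some $\tilde h \in \Sigma$ lies over an $h$ for
which $K_h$ is null.

Fix a large $m$, and a basis $(Y_i)$ of $\g^1$. Since
$\exp\eps Y_i \in \Sigma$, (A) provides smooth columns $x_i$ of norm at most
$1$, supported within $\eps/m$ of these elements, such that
\[
b := b_m + \sum_i\bigl(1 - \b_f(x_i^*x_i)\bigr)
\qquad\text{has}\qquad \phi(b) < \eta := 2/m.
\]
Choose a unit vector $\Omega$ in $\{b \leq \eta\}$, and write
$\|y\|_\Omega^2 := \langle\b_f(y^*y)\Omega,\Omega\rangle$.

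We first produce a column of high frequency along $K$. By (A), there are
columns $y_n$ of norm at most $1$, whose supports shrink to $\tilde h$, with
$y_n^*y_n \to 1$ strongly. For $k,k' \in K$, every weak limit point of
$\b_k(y_n)^*\b_{k'}(y_n)$ is supported at a conjugate of
$h^{-1}k''hk''^{-1}$, where $k'' = k^{-1}k'$. By \eqref{eq:atom}, this
sequence tends weakly to zero for almost all $(k,k')$. Take also a column
$y'$ from (A), supported very near $\tilde h^{-1}$, with
$\|y'\|_\Omega > 0.95$. The products $y_ny'$ are eventually supported in
$U_{\eps/4}$, and $\|y_ny'\|_\Omega \to \|y'\|_\Omega$. By dominated
convergence, their averages over $K$ against any integrable function tend
to zero in $\|\cdot\|_\Omega$.

Let $A_j$ be the filter on $\kl$, with $R = 2^j$, of a fixed function whose
transform is $1$ on the unit ball and vanishes outside the ball of
radius~$2$. Choose $j_0 \geq 4$ with
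$2^{j_0} \geq m\,(1 + \max_i\|x_i\|_{C^1})$. Smoothing $y_ny'$ slightly, for
large $n$, we get a smooth column $q$ with
\[
\|q\| \leq 1, \qquad \supp q \subseteq U_{\eps/2}, \qquad
\|q\|_\Omega \geq 0.9, \qquad \|A_{j_0}q\|_\Omega \leq 0.5.
\]
Since $A_jq \to q$ and $\sum_{j\geq4}j^{-2} < 0.4$, some $j \geq j_0$ has
$\|(A_{j+1} - A_j)q\|_\Omega \geq j^{-2}$. Put $R := 2^j$ and
$y := (A_{j+1} - A_j)q/C$, with $C$ chosen to make $\|y\| \leq 1$. The
frequencies of $y$ along $\kl$ have size about $R$, and
$\|y\|_\Omega \geq j^{-2}/C$.

This lower bound may tend to zero, so $y$ must be normalized, at a place
where $b$ is small. Form $X$ and $H$ as in \eqref{eq:X}, with $h_0 = e$ and
$\dl = \eps$, and put $T_r := r^{1/2}X(H+r)^{-1}$, so that $\|T_r\| \leq 1/2$.
By \eqref{eq:braid} and \eqref{eq:stable}, $Xb = (b + a)X$, where
$\|a\| \leq C\eps^{3/4}$. Then $[H,b] = X^*(a - a^*)X$, and therefore
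\[
T_r\,b = (b + a_r)\,T_r, \qquad
a_r := a - X(H+r)^{-1}X^*(a - a^*), \qquad \|a_r\| \leq \eta.
\]
Choose $r > 0$ and an integer $l \geq 0$ to maximize
\[
\Theta(r,l) := (2\eta)^{-l}\,r^{1/4}\,\|T_r\,b^l\Omega\|.
\]
The maximum exists, since
$\Theta \leq 2^{-l}r^{1/4}\min(1/2,Cr^{-1/2})$. From
$\Theta(1,0) \geq j^{-2}/C$ we get $r \geq j^{-8}/C$.

Put $v := T_rb^l\Omega$. Maximality in $l$ gives $\|bv\| \leq 3\eta\|v\|$. To
use maximality in $r$, let $x := r(H+r)^{-1}$, so that
$T_r^*T_r = x(1-x)$. Applying $(r\,d/dr)^2$ to $r^{3/2}H(H+r)^{-2}$ multiplies
it by
\[
(\tfrac32 - 2x)^2 - 2x(1-x) \geq \tfrac14 - 6x(1-x).
\]
The second derivative of $\Theta^2$ is nonpositive, so
$\|T_r^*v\|^2 \geq \|v\|^2/24$. Moreover
$\|bT_r^*v\| = \|T_r^*(b + a_r^*)v\| \leq 2\eta\|v\|$. The unit vector $\zeta$
along $T_r^*v$ therefore satisfies
\begin{equation}
\|b\zeta\| \leq 10\eta, \qquad
\langle H(H+r)^{-1}\zeta,\zeta\rangle \geq \|T_r\zeta\|^2 \geq 1/24.
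\label{eq:zeta}
\end{equation}

Now take fixed densities $f'$ and $f''$, with $f'$ slightly wider than $f$
and $f''$ very narrow, such that $f \leq Cf'(g^{-1}\,\cdot)$ for
$g \in \supp f''$. Normalize $y$ using $f'$, with $t := r$, obtaining $H'$,
$w$ and $u$. Then $\b_g(H') \geq H/C$ for $g \in \supp f''$. By operator
monotonicity, $\b_{f''}(w^*w) \geq H(H+r)^{-1}/C$. Choosing $L$ large,
independently of $m$, we deduce from \eqref{eq:u} and \eqref{eq:zeta} that
\begin{equation}
\langle\b_{f''}(u^*u)\zeta,\zeta\rangle \geq 1/C.
\label{eq:mass}
\end{equation}
Let $\Psi$ be a filter on $\kl$ whose transform is $1$ on
$\{1/2 \leq |\xi| \leq 8\}$ and vanishes near~$0$. By \eqref{eq:filters} and
\eqref{eq:freq},
\[
\|\Psi u - u\| \leq C\,j^{16}\,2^{-j/2},
\]
which tends to zero as $m \to \infty$. Replace $u$ by $\Psi u$. Its
derivatives $\partial_{DZ}u$ for $Z \in \kl$ are now bounded independently of
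$m$. As $q$ is smooth, $u$ is Lipschitz for $G$, so a large $S \geq R$ bounds
those for $Z \in \pl$ as well.

This defines our scales. By \eqref{eq:zeta}, we may alter $\zeta$ by $o(1)$
to put it in $\{b_m \leq 1/4\}$, and every point has $\|x_i\|_p = 1$. The
choice of $j_0$ makes $\partial_{DZ}x_i \to 0$, so each $(Y_i,0)$ lies in
$\La_p$. By \eqref{eq:mass}, some point has $\|u\|_p > 0$. Since $\Psi u = u$
in the limit, the spectral measure of $u$ is carried by frequencies with
$\xi|_\kl$ bounded away from~$0$. By (C), $\La_p$ contains some $(Y,\xi)$ with
$\xi|_\kl \neq 0$. By \eqref{eq:generic} and $G$-invariance, it contains one
with $\xi|_{\g^1} \neq 0$. Together with the $(Y_i,0)$, this gives
$\rk\La_p \geq d$.

\paragraph{Intermediate frequencies.}
Fix $\ka_0 > 0$, small in terms of $G$ and our norms only. For a given $m$,
call a scale \emph{good at level $\ell$} if there are orthonormal vectors
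$v_1,\dots,v_d \in \dd^1$, columns $u_i$ of type $(v_i,\ka_0)$, and a unit
vector $\zeta$ in $\{b_m \leq \ell\}$, such that
\[
\langle c\,\zeta,\zeta\rangle \leq 1/2, \qquad\text{where}\quad
c := \sum_i\bigl(1 - \b_f(u_i^*u_i)\bigr).
\]
Two implications relate this condition to the limit groups.

First, \emph{if a sequence of scales is good at levels $\ell \leq 1/2$, then
some point for the corresponding vectors has $\rk\La_p \geq d$.} Indeed, some
point has $p(c) \leq 1/2$, so that $\|u_i\|_p^2 \geq 1/2$ for all $i$. The
second moment of the spectral measure of $u_i$, about the frequency of
$\lim v_i$, is at most $C\ka_0^2$. By (C), $\La_p$ contains a vector within
$C\ka_0$ of each $\lim v_i$. For small $\ka_0$, the images of these vectors
under $\Pi$ are linearly independent.

Secondly, \emph{if $\rk\La_p \geq d$ at a point defined by vectors in
$\{b_m \leq \ell\}$, then the scales are good at level
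$\ell + \sqrt\eps$.} By \eqref{eq:span}, we can choose orthonormal
$v_i \in \dd^1 \cap \La_p$ and columns $u_i$ of type $(v_i,\ka_0)$ with
$p(c) < 1/4$. Let $z := F_1(c)$, where $F_1$ is smooth, equal to $1$ on
$[0,1/4]$, and zero beyond $1/3$. Since $p$ is a point,
$\lim\|z\zeta\| > 0$. By \eqref{eq:commute},
$\|[z,b_m]\| = O(\eps^{3/4}) = o(\sqrt\eps)$. If $F$ is smooth, equal to $1$ on
$(-\infty,0]$ and to $0$ on $[1,\infty)$, it follows that
\[
F\bigl((b_m - \ell)/\sqrt\eps\,\bigr)\,z\zeta = z\zeta + o(1).
\]
The left side, once normalized, is the required vector.

\vspace{6pt}

For each $m$, start from the high-frequency scale and repeat the
substitution
\[
(\eps,R,S) \longmapsto \bigl(\eps/2,\ \max(R/2,m),\ \max(S/2,m)\bigr)
\]
until $R = S = m$. Assign to each scale of this finite chain the level $1/4$
plus the sum of the numbers $\sqrt\eps$ up to that scale. However long the
chain may be, its levels stay below $1/2$ for large $m$.

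The first scale is good, by the second implication. The last is not, by the
first implication and the bound at low frequencies. So we may choose, for
each $m$, a good scale whose successor is not good. For this sequence of
good scales, some point has $\rk\La_p \geq d$. The rank is the same for the
successors, which the second implication then shows to be good. This is the
desired contradiction, and so $K \subseteq I$.

In view of the reduction to \eqref{eq:standing}, the main result is now
established.

\begin{thm}
Let $\a$ be a continuous action of a Lie group $G$ on a factor $M$, and let
$N$ be the smallest closed subgroup such that
$M' \cap (M \rtimes G) \subseteq M \rtimes N$. Then $N$ is normal, and
$\a_{\exp Y}$ is inner for every $Y \in \mathfrak n^\infty$. Thus the image of
$N^0$ in $\operatorname{Out}(M)$ is nilpotent. \qed
\end{thm}

If $\a$ is outer, $N^0$ is therefore nilpotent, and lies in the nilradical
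of $G$. Suppose that the nilradical acts strictly outerly. Then so does
$N^0$; but $N^0$ is its own support, so it is trivial. Hence $N$ is discrete,
and an outer action of a discrete group is strictly outer. The converse is
obvious, and we obtain the following criterion.

\begin{cor}
An outer action of a Lie group on a factor is strictly outer if and only if
its restriction to the nilradical is strictly outer. \qed
\end{cor}

\begin{exmp}
Let $G = V \rtimes \R$, where $V$ is a vector group on which $\R$ acts with an
invertible generator. This covers the $ax+b$ group, the group
$\mathrm{Sol}$ and the universal cover of the motion group of the plane. If
$V$ acts outerly, then $N^0$ lies in $V$. Likewise, for an outer action of
the Poincar\'e group, strict outerness can be tested on the translations
alone. For a semisimple group, there is nothing left to test.
\end{exmp}

\begin{exmp}
\label{ex:heis}
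``Nilpotent'' cannot be improved to ``abelian''. Take a quantum Heisenberg
manifold \cite{RHeis} with generic parameters. Its von Neumann algebra is
the factor $L^\infty(\mathbb T^2) \rtimes \Z$ of an ergodic translation. The
centre of the Heisenberg group acts through the dual action of the circle,
of which only countably many elements are inner. The representation on
$L^2(M)$ is that of the classical nilmanifold, so the action is transitive
by Example~\ref{ex:heat} below, and $N$ is the whole Heisenberg group.
\end{exmp}

\section{Noncommutative homogeneous spaces}
\label{sec:homog}

An ergodic nonsingular action on a measure space $\mathcal X$ is essentially
transitive exactly when $(g,x) \mapsto (gx,x)$ sends the product measure
class on $G \times \mathcal X$ to one that is absolutely continuous on
$\mathcal X \times \mathcal X$. This suggests a definition. We call an action
of $G$ on a von Neumann algebra $M$ \emph{transitive} if it is ergodic on
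the centre, and if the bimodule $L^2(G,L^2M)$ of Section~\ref{sec:dist}
extends to a normal representation of $M \vox M^{\mathrm{op}}$. The usual
notions of homogeneous space satisfy this condition.

\begin{exmp}
Every ergodic action of a compact group is transitive; so, more generally,
is every integrable ergodic action \cite{RInt}, and in particular every
Galois object \cite{DC}. Indeed, let $\varphi$ be the weight obtained by
averaging over $G$. Then
$x \ox \zeta \mapsto (g \mapsto \a_{g^{-1}}(x)\zeta)$ is an isometric bimodule
map from $L^2(M,\varphi) \ox L^2M$, using right Haar measure on $G$. The
translates of its range under $L^\infty(G)$ are total.
\end{exmp}

\begin{exmp}
\label{ex:heat}
Let a connected group act ergodically, preserving a faithful normal tracial
state $\tau$. Suppose that the heat operator $\int k(g)\,\a_g\,dg$ is
Hilbert--Schmidt on $L^2M$, as happens for finitely summable homogeneous
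spectral triples such as those of \cite{GG}. Its kernel is then a square
integrable density for the functional
$a \ox b \mapsto \int k(g)\,\tau(\a_g(a)b)\,dg$, which is thus normal. Since
$k > 0$, the corresponding vector is cyclic for the bimodule actions
together with $L^\infty(G)$. Hence the action is transitive.
\end{exmp}

Now consider any transitive action. Restricting the normal representation
to the centres shows that the centre of $M$ is $L^\infty(G/H)$ for a closed
subgroup $H$. By Takesaki's imprimitivity theorem \cite{Tak}, $M$ is induced
from an action of $H$ on a factor $M_0$. Disintegrate $L^2(G,L^2M)$ over
$G/H \times G/H$. Up to automorphisms on either side, the fibres are the
bimodule $L^2(H,L^2M_0)$. So $H$, and hence $H^0$, acts transitively
on~$M_0$.

For $H^0$, the algebra $E$ is the commutant of a normal representation of
the factor $M_0 \vox M_0^{\mathrm{op}}$. It is therefore a factor, and the
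support is all of $H^0$. By the theorem, the subgroup $K$ with Lie algebra
$\hl^\infty$ acts by inner automorphisms.

Let $H_1 \subseteq H^0$ be a connected Lie subgroup whose Lie algebra
$\hl_1$ satisfies $\hl_1 + \hl^\infty = \hl$. Any Cartan subalgebra has this
property, and is nilpotent. The product map $K \times H_1 \to H^0$ is a
surjective submersion. A measurable choice of unitaries implementing $K$
then shows that $L^2(H^0,L^2M_0)$ and $L^2(H_1,L^2M_0)$ have isomorphic
multiples. So $H_1$ is transitive too. If $\hl$ is perfect we may take $H_1$
trivial; then $M_0 \vox M_0^{\mathrm{op}}$ acts normally and irreducibly on
$L^2M_0$, which forces $M_0$ to be of type~I. We have reached the following
structure theorem.

\begin{thm}
Every transitive action of a Lie group $G$ on a von Neumann algebra is
induced from an action of a closed subgroup $H$ on a factor $M_0$, such that
$\hl^\infty$ acts by inner automorphisms. The connected nilpotent subgroup
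defined by any Cartan subalgebra of $\hl$ acts transitively on $M_0$. If
$\hl$ is perfect, then $M_0$ is of type~\textup{I}. \qed
\end{thm}

Thus a connected Lie group which acts transitively on a factor, and in
which no nontrivial one-parameter subgroup acts by inner automorphisms,
must be nilpotent. This holds in infinite volume and for factors of any
type.

When $H^0$ is compact, we may take for $H_1$ its connected centre $T$, and
the Moyal product reappears. Indeed, the constant function with value the
vector of a faithful $T$-invariant state generates a copy of the standard
bimodule of $M_0^T$. That bimodule extends normally, so $M_0^T$ is atomic.
For a minimal projection $e$ of $M_0^T$, the torus acts ergodically on
$eM_0e$, which is then a twisted group algebra of a free abelian group
\cite{OPT}. Hence $M_0$ is an amplification of a noncommutative torus,
possibly of dimension zero. For compact groups, then, the answer to
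V\'arilly's question is that commuting directions are unavoidable. This also
covers the homogeneous spaces of the deformed quantum groups used in
\cite{Var}, whose ergodic actions are twists of those of the undeformed
group \cite{DV}.

For general Lie groups, Example~\ref{ex:heis} shows that nilpotent groups
must be admitted. We have not classified their transitive actions, nor
determined which nilpotent groups are supports of outer actions. The two
theorems show that, modulo induction and inner automorphisms, no other
connected groups need be considered.

\end{document}
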